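\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pr}{{\rm pr}}
\newcommand{\id}{{\rm id}}
\newcommand{\cF}{\mathcal F}

\begin{document}
\title[The soul theorem for singular limit spaces]
{The soul theorem for singular limit spaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local models in Perelman's collapsing theorem for $3$-manifolds are
supplied by a soul theorem for singular metrics. We prove such a theorem
in every dimension: {\itshape an open Alexandrov space of non-negative
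curvature, all of whose iterated spaces of directions are spheres, is
homeomorphic to an $\R^k$-bundle over its soul.} The hypothesis holds for
every non-collapsed limit of Riemannian manifolds with sectional
curvature bounded from below. This establishes Yamaguchi's generalized
soul conjecture for open tubular neighborhoods. It was known in
dimensions at most four, for souls of codimension at most two, and in
some special cases. The main geometric step is a splitting theorem in
which a line is replaced by a distance non-increasing retract without
boundary. We give applications to the local topology of collapsing
manifolds.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

To understand a small ball in a collapsed manifold with curvature
$\ge -1$, one rescales it and passes to a limit. The limit is an open
Alexandrov space of non-negative curvature. It need not be smooth, so the
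soul theorem of Cheeger and Gromoll \cite{CG} does not apply to it. In
dimension three the required substitute is due to Shioya and Yamaguchi
\cite{SY}. A shorter proof of it is one of the main steps in the proof of
Perelman's collapsing theorem by Cao and Ge \cite{CaoGe}. The purpose of
this paper is to remove the restriction on the dimension.

\subsection{Statement of the soul theorem and the obstacles to its proof}

All Alexandrov spaces below are complete and finite dimensional. Such a
space is {\it open} if it is non-compact and has no boundary. It is {\it
topologically nice} if all its iterated spaces of directions
$\Sigma_x$, $\Sigma_\xi(\Sigma_x),\dots$ are homeomorphic to spheres.
Kapovitch \cite{Kap02} proved that non-collapsed limits of Riemannian
manifolds with a uniform lower sectional curvature bound are
topologically nice. We call a $1$-Lipschitz map {\it short}.

Perelman \cite{Per91} showed that an open space $X$ of non-negative
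curvature has a {\it soul}. This is a compact convex subset $S$ without
boundary, together with a short deformation retraction $P:X\to S$.

\begin{theorem}[\textbf{Soul Theorem}]\label{main}
Let $X$ be an open, topologically nice, $n$-dimensional Alexandrov space
of non-negative curvature, and let $S$ be a soul of codimension $k$. Then
$S$ is topologically nice, and in particular is a closed manifold. The
space $X$ is homeomorphic to the total space of a locally trivial
$\R^k$-bundle over $S$, and so is the open neighborhood
$B(S,\varepsilon)$ for all small $\varepsilon>0$.
\end{theorem}

Yamaguchi \cite{Ya4} proved this for $n=4$, and conjectured that in every
dimension a tubular neighborhood of $S$ is a disk bundle over $S$; see
also the introduction of \cite{LR}. The case $k=1$ is in \cite{SY}. The
case $k=2$ follows from work of Li \cite{Li} and Li--Rong
\cite[Theorem F]{LR}. Li and Rong also treated the case in which every
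normal direction at some regular point of $S$ is tangent to a ray
\cite[Theorem E]{LR}.

\begin{example}
It is not enough to assume that $X$ is a topological manifold. Let $H^3$
be the Poincar\'e homology sphere with curvature $1$, and let
$X=S^1\times C(H^3)$. By the double suspension theorem \cite{Can}, $X$ is
a $5$-manifold. Its soul is a circle. Its fundamental group at infinity
is $\Z\times\pi_1(H^3)$, so it is not an $\R^4$-bundle over a circle.
\end{example}

There are two obstacles to a proof of Theorem \ref{main}. First, there is
no evident bundle projection. In the smooth case $P$ is a Riemannian
submersion \cite{Per94b}, but the corresponding statement for Alexandrov
spaces is Perelman's submetry conjecture, which we neither use nor prove.
Second, the distance function from $S$ may have critical points. This
already happens at the two corners of the doubled half-strip. In
dimensions three and four both obstacles are overcome by going through
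the possible dimensions of the convex sets in the soul construction. Our
replacement for that analysis rests on the following result.

We say that a non-negatively curved space has {\it Euclidean growth} if
its asymptotic cone has the same dimension as the space itself.

\begin{theorem}[\textbf{Splitting Theorem}]\label{split}
Let $Y$ be an open Alexandrov space of non-negative curvature which is a
topological manifold. Let $P:Y\to T$ be a short retraction onto a convex
subset $T$ without boundary. If $Y$ and $T$ have Euclidean growth, then
$Y$ is isometric to a product $T\times F$, in such a way that
$T=T\times\{f_0\}$ and $P$ is the projection.
\end{theorem}

The fibers in Theorem \ref{main} are open disks. We do not claim that the
bundle has a linear structure group, or that it contains a closed disk
bundle.

\subsection{Applications to collapsing manifolds}

The first consequence is a soul theorem for almost non-negative
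curvature.

\begin{cor}\label{cor1}
Let $(M_i^n,p_i)$ be complete Riemannian manifolds with $\sec\ge-1/i$,
converging without collapse to a non-compact space $Y$. For every large
$R$ and all $i\ge i(R)$, the open ball $B(p_i,R)$ is homeomorphic to an
$\R^k$-bundle over the soul of $Y$.
\end{cor}

Suppose now that $(M_i^n,p_i)\to(Z,p)$, with $\sec\ge-1$ and
$1\le m=\dim Z<n$, and fix a small $r>0$. Yamaguchi's rescaling theorem
\cite[Theorem 3.2]{YaE} gives, after passing to a subsequence, points
$\hat p_i$ with $|p_i\hat p_i|\to0$ and the following alternative. Either
$B(\hat p_i,r)$ is a disk, or there are $\delta_i\to0$ such that the
distance from $\hat p_i$ has no critical values in $(\delta_i,r]$ and
$(\delta_i^{-1}M_i,\hat p_i)$ converges to a non-negatively curved space
$Y$ with $\dim Y\ge m+1$.

\begin{cor}\label{cor2}
In the second case, if $\dim Y=n$, then for large $i$ the open ball
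$B(\hat p_i,r)$ is homeomorphic to an $\R^k$-bundle, $k\ge m$, over a
closed manifold carrying an Alexandrov metric of non-negative curvature.
In particular, if $m=n-1$, this ball is always homeomorphic to $\R^n$ or
to an $\R^{n-1}$-bundle over a circle.
\end{cor}

For oriented $3$-manifolds collapsing to a surface, the last sentence
gives the balls and solid tori which appear in \cite{SY} and
\cite{CaoGe}.

\subsection{Outline of the proof}

In Section \ref{cones} we prove Theorem \ref{split} for cones, by
combining Alexander duality with a rigidity theorem of Rong and Wang.

In Section \ref{leaves} we prove it in general. We move $T$ inwards by
the gradient flows of Busemann functions and outwards along rays, and
show that the resulting copies of $T$ fill $Y$. The dimension count which
completes this argument is adapted from the proof of Yamaguchi's
rescaling theorem.

In Section \ref{infinity} we show that the critical points of the
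distance from $S$ do not affect the homotopy type of $X$ at infinity.

By Theorem \ref{split}, $X$ is close to a product at all small scales,
uniformly along $S$. In Section \ref{gluing} we glue these products by
the method of Perelman's stability theorem. We obtain an open set
$E\subset X$ which is an $\R^k$-bundle over $S$, and Siebenmann's open
collar theorem shows that $X$ is homeomorphic to $E$.

\section{Background on Perelman's theory and gradient flows}

We use the following standard facts; see \cite{BGP}, \cite{Per91},
\cite{Per94a}, \cite{Kap07} and \cite{Pet}. A closed subset is {\it
convex} if any two of its points are joined within it by a shortest path.
The cone over $\Sigma$ is denoted by $C(\Sigma)$, and its vertex by $o$.

\smallskip\noindent{\bf Stability and fibration.}
If $(X_i,x_i)\to(X,x)$ without collapse, then for each $R$ and all large
$i$ there are open embeddings $B(x,R)\to X_i$ which converge to the
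identity and whose images contain $B(x_i,R-1)$. Hence being a manifold,
and having no boundary, pass to non-collapsed limits. A proper distance
function without critical points is a locally trivial fibration. A
non-negatively curved space of Euclidean growth is homeomorphic to its
asymptotic cone, and so is contractible.

\smallskip\noindent{\bf Homology.}
A space without boundary has a mod $2$ fundamental class, with locally
finite support, which is non-zero in the local homology at every point.
Its manifold points form a connected open set whose complement has
codimension at least two. At a boundary point the local homology
vanishes. A space of curvature $\ge1$ with boundary is contractible. A
convex subset without boundary and of full dimension in a connected space
is the whole space.

\smallskip\noindent{\bf Gradient flows.}
Let $\varphi$ be semi-concave and locally Lipschitz. Then
$d\varphi(w)\le\langle\nabla\varphi,w\rangle$. Gradient curves depend
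continuously, and $|\nabla\varphi|$ depends lower semi-continuously, on
the function and the point. If $\varphi$ is concave, its gradient flow is
short, and a gradient curve $y_t$ satisfies
\begin{equation}\label{evi}
\tfrac{d^+}{dt}\tfrac12|y_tq|^2\le\varphi(y_t)-\varphi(q)
\end{equation}
for every point $q$. Letting $t\to\infty$, we see that the maximum set of
$\varphi$, if non-empty, is the image of a short retraction. At a
non-boundary point there is a {\it supporting vector} $s$, which
satisfies $d\varphi(w)\le-\langle s,w\rangle$ for all $w$. In
non-negative curvature the gradient exponential map
${\rm gexp}_x:T_xY\to Y$ is short, and it sends the initial vector of a
shortest path to its endpoint.

\smallskip\noindent{\bf Rays.}
Let $Y$ be non-compact and non-negatively curved, with asymptotic cone
$C(Y(\infty))$. Every ray has an ideal point in $Y(\infty)$. For each
$y$, the resulting map from the set of ray directions in $\Sigma_y$ to
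$Y(\infty)$ is short and onto. The Busemann function
$b=\lim(t-|\gamma(t)\,\cdot\,|)$ of a ray $\gamma$ with ideal point $\nu$
is convex, and its blow-down is $\langle\cdot,\nu\rangle$. The first
variation formula gives
\begin{equation}\label{db}
d_yb(w)=\max_u\,\langle u,w\rangle ,
\end{equation}
where $u$ runs over the directions of the rays from $y$ along which $b$
grows at unit speed. All of these rays have ideal point $\nu$.

\begin{lemma}\label{const}
Let $f$ be a Lipschitz convex function on a space without boundary. If
$f(x)\le o(|x_0x|)$ as $x\to\infty$, or if the space is compact, then $f$
is constant.
\end{lemma}

\begin{proof}
Otherwise $df(w)>0$ for some direction $w$. There is an infinite
quasi-geodesic with initial direction $w$, and $f$ is convex along it
\cite{Pet}. So $f$ grows at least linearly in its length, which
contradicts the hypothesis.
\end{proof}

\section{Convex cones, dual sets and joins}\label{cones}

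For a closed subset $A$ of a space $\Sigma$ of curvature $\ge1$, put
$$A'=\{v\in\Sigma:\ |vA|\ge\pi/2\}.$$
This is the dual set of Gromoll and Grove \cite{GG}. The cone $C(A')$ is
the minimum set of the convex function
$v\mapsto\max\{0,\max_{a\in A}\langle v,a\rangle\}$, so it is convex. By
letting $|w|\to\infty$, one sees that
\begin{equation}\label{dual}
|vw|\ge|w|\ \text{ for all } w\in C(A)\quad\Longrightarrow\quad v\in C(A').
\end{equation}

\begin{theorem}[Rong--Wang \cite{RW}]\label{RW}
Let $A$ and $B$ be compact convex subsets of a space $\Sigma$ of
curvature $\ge1$, with $|AB|\ge\pi/2$ and $\partial A=\varnothing$. Then
$\dim A+\dim B\le\dim\Sigma-1$. If equality holds and
$\partial B=\varnothing$, then $\Sigma=(\hat A*\hat B)/\Gamma$. Here
$\Gamma$ is a finite group acting effectively and isometrically on each
factor of the join, $A=\hat A/\Gamma$ and $B=\hat B/\Gamma$.
\end{theorem}

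\begin{prop}\label{cone}
Suppose that the non-negatively curved cone $C(\Sigma)$ is a topological
manifold. Let $P$ be a short retraction onto a convex subcone $C(A)$
without boundary, where $\varnothing\ne A\ne\Sigma$. Then
$C(\Sigma)=C(A)\times C(A')$, and $P^{-1}(o)=C(A')$.
\end{prop}

\begin{proof}
Put $B=A'$, $a=\dim A$, $b=\dim\Sigma-1-a$ and $K=P^{-1}(o)$. By
\eqref{dual}, $K\subset C(B)$. Since $P$ retracts $C(\Sigma)-K$ onto
$C(A)-\{o\}$, we have
\begin{equation}\label{link}
[A]\ne0\quad\text{in }\tilde H_a(C(\Sigma)-K;\Z_2).
\end{equation}
In particular $[A]\ne0$ in $\tilde H_a(\Sigma-B;\Z_2)$. The space
$\Sigma$ is a homology manifold with the homology of a sphere, so
Alexander duality gives $\tilde H^b(B;\Z_2)\ne0$.

If $a=0$, then $C(A)$ is a line, and the cone splits. If $b=0$, then $B$
is disconnected, so $C(B)$ is a line. Then $\Sigma=B*B'$, and $A=B'$
because $A\subset B'$ has full dimension and no boundary.

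Suppose that $a,b\ge1$. Then $\dim B\ge b$, and $B$ has no boundary since
it is not contractible. By Theorem \ref{RW}, $\dim B=b$ and
$\Sigma=(\hat A*\hat B)/\Gamma$. We show that $\Gamma$ is trivial.

Choose a small open disk $V\subset B$ over which $\Gamma$ acts freely. It
has a neighborhood $V\times C(\hat A)$ in $\Sigma$, so $\hat A$ is a
homology sphere. With coefficients in $\Z$ or $\Z_2$, the map
$H^b_c(V)\to H^b(B)$ is onto. By naturality of duality,
$H_a(\Sigma-B)\cong H^b(B)$ is therefore generated by the meridian
$\hat A$. Now $\Sigma-B$ deformation retracts onto $A$ along the segments
of the join, and this carries the meridian to the quotient map
$q:\hat A\to A$. Thus $q$ is onto on $H_a$, for both coefficient rings.
With $\Z_2$ coefficients this says that $|\Gamma|$ is odd. Hence $\Gamma$
preserves the orientation of $\hat A$, and $q$ has integer degree
$|\Gamma|$. It follows that $|\Gamma|=1$.

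Finally, suppose that some $v\in C(B)$ is not in $K$. The cycle
$A\times\{o\}$ is homologous to $A\times\{v\}$ in the complement of
$C(B)$, and $A\times\{v\}$ bounds in $C(A)\times\{v\}$, which misses $K$.
This contradicts \eqref{link}.
\end{proof}

\begin{cor}\label{tangent}
Let $Y$ be an Alexandrov space which is a topological manifold. Let $P$
be a short retraction onto a convex subset $L$ without boundary, with
$0<\dim L<\dim Y$. For each $z\in L$,
$$T_zY=T_zL\times C(N_z),\qquad N_z=(\Sigma_zL)'.$$
A shortest path $c$ from $z$ with initial vector $(u,v)$ satisfies
\begin{equation}\label{speed}
\limsup_{t\to0^+}\,|z\,P(c(t))|/t\le|u|.
\end{equation}
If $Y$ is topologically nice, then so is $L$, and $N_z$ is a sphere.
\end{cor}

\begin{proof}
Apply Proposition \ref{cone} to any subsequential blow-up of $P$ at $z$.
This blow-up is short and sends $(o,v)$ to $o$, which gives
\eqref{speed}. For the last assertion, note that each factor of a join is
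an iterated space of directions of the join.
\end{proof}

\section{Leaves and the proof of the splitting theorem}\label{leaves}

Let $(Y,T,P)$ be as in Theorem \ref{split}. Put $s=\dim T$ and
$k=\dim Y-s$. We may assume $s,k\ge1$. Proposition \ref{cone}, applied to
a blow-down of $P$, gives
$$Y(\infty)=T(\infty)*N,\qquad \dim N=k-1.$$
A ray is {\it normal} if its ideal point belongs to $N$.

\begin{definition}
A {\it leaf} is a subset $L\subset Y$ such that $P:L\to T$ is a bijective
isometry, and the Busemann function of every normal ray is constant on
$L$. We denote the inverse of $P|_L$ by $j_L$.
\end{definition}

Isometric sections of submetries are studied in \cite{LR}. Here we do not
yet know that $P$ is a submetry, and the problem is to produce such
sections.

The Busemann function of a normal ray grows sublinearly on $T$, so $T$ is
a leaf by Lemma \ref{const}. Every leaf $L$ is convex and has the short
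retraction $j_L\circ P$, so Corollary \ref{tangent} applies to it. A
limit of leaves is a leaf. If $\gamma$ is a normal ray starting at
$z\in L$, then $\gamma'(0)\in N_z$, by hinge comparison and the constancy
of its Busemann function on $L$.

\subsection{Moving a leaf}

\begin{lemma}\label{rigid}
Let $L$ be a leaf, and let $j_t:T\to Y$, $t\ge0$, be a continuous family
of short maps with $j_0=j_L$ and
$$|j_t(x)\,j_0(x')|^2\le|xx'|^2+t^2\qquad\text{for all }x,x'\in T.$$
Then each $j_t(T)$ is a leaf.
\end{lemma}

\begin{proof}
The short map $g=P\circ j_t$ satisfies $|g(x)x'|^2\le|xx'|^2+t^2$. It is
properly homotopic to the identity, and hence is onto. Let $\beta$ be the
supremum of the Busemann functions of all rays in $T$ from a fixed point.
Sending $x'$ to infinity along these rays gives $\beta\circ g\ge\beta$.

Each sublevel set $K$ of $\beta$ is compact, and the preceding facts show
that $g(K)\supset K$. A right inverse $K\to K$ of $g$ does not decrease
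distances. Such a self-map of a compact metric space is a bijective
isometry. Hence $g$ maps every $K$ isometrically onto itself, and $g$ is
an isometry of $T$.

Since $j_t$ and $P$ are short, $P$ maps $j_t(T)$ isometrically onto $T$.
The Busemann function of a normal ray is bounded on $j_t(T)$, and so is
constant there by Lemma \ref{const}.
\end{proof}

\begin{lemma}\label{inward}
If $b$ is the Busemann function of a normal ray, then the gradient flow
$\Phi_t$ of $-b$ carries leaves to leaves.
\end{lemma}

\begin{proof}
For $y,q$ in a leaf $L$ we have $b(q)-b(\Phi_t(y))\le t$. By \eqref{evi},
$|\Phi_t(y)\,q|^2\le|yq|^2+t^2$. Apply Lemma \ref{rigid} to
$\Phi_t\circ j_L$.
\end{proof}

The next lemma uses flat half-strips, as in \cite{CG}, \cite{SY} and
\cite{Ya4}.

\begin{lemma}\label{outward}
Let $z$ be a point of a leaf $L$. For almost every $\nu\in N$, every ray
from $z$ with ideal point $\nu$ is contained in the union of the leaves.
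\end{lemma}

\begin{proof}
The directions of the normal rays from $z$ form a subset of $N_z$, which
has finite $(k-1)$-dimensional Hausdorff measure. This subset maps onto
$N$ by a short map, so almost every fiber is finite
\cite[2.10.25]{Fed}. Fix $\nu$ with finite fiber. For $x\in L$, let $Q_x$
be the set of rays from $x$ with ideal point $\nu$.

Let $c:[0,\ell]\to L$ be a unit speed shortest path from $x$ to $x'$, and
let $\gamma\in Q_x$. The function $t\mapsto|c(a)\gamma(t)|^2-t^2$ is
concave. Its slope tends to $0$, because the Busemann function of
$\gamma$ vanishes on $L$. So it is non-decreasing. It is also at most
$a^2$, by hinge comparison. Thus
$$|c(a)\gamma(t)|^2=a^2+t^2 .$$
Using the product structure of $T_xY$, define a short map
$$\Pi:[0,\ell]\times[0,\infty)\to Y,\qquad
\Pi(a,t)={\rm gexp}_x\big(a\,c'(0),\,t\,\gamma'(0)\big).$$
It sends the segment from $(a,0)$ to $(0,t)$ isometrically to a shortest
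path. Letting $t\to\infty$, we see that $\gamma_a=\Pi(a,\cdot)$ is a ray.
It stays at bounded distance from $\gamma$, so $\gamma_a\in Q_{c(a)}$.

The map $\gamma\mapsto\gamma_\ell$ is a bijection $Q_x\to Q_{x'}$.
Indeed, $\Pi$ sends the segments issuing from the corner $(\ell,0)$ to
shortest paths. Their initial directions form a curve of length at most
$\pi/2$ from $\Sigma_{x'}L$ to $N_{x'}$. In a join, such a curve is
determined by its endpoints. Hence the same construction, applied to
$\gamma_\ell$ and the reverse of $c$, gives back $\Pi$ and $\gamma$.

So all the sets $Q_x$ have the same finite cardinality. Topologize
$Q=\bigcup Q_x$ by the injection $\gamma\mapsto(\gamma(0),\gamma(1))$.
For $x'$ near $x$, the inequality
$|\gamma(1)\gamma_\ell(1)|\le|xx'|$ shows that exactly one element of
$Q_{x'}$ lies near each element of $Q_x$. Thus $Q\to L$ is a covering.

Since $L$ is contractible, every element of $Q_z$ lies on a continuous
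section $\sigma:L\to Q$. By uniqueness of lifts, $\sigma$ is given along
each shortest path by a half-strip $\Pi$. Therefore
$x\mapsto\sigma(x)(t)$ is short for every $t$, and Lemma \ref{rigid}
applies.
\end{proof}

\begin{prop}\label{fill}
Every point of $Y$ lies on exactly one leaf.
\end{prop}

\begin{proof}
The union $Z$ of the leaves is closed and non-empty. Suppose that
$y\notin Z$. Let $z\in Z$ be a nearest point to $y$, let $L$ be a leaf
through $z$, and let $w$ be the direction of a shortest path from $z$ to
$y$. The initial vector $\xi$ of any curve in $Z$ starting at $z$
satisfies $\langle\xi,w\rangle\le0$. In particular, $w\in N_z$.

Take $\nu$ as in Lemma \ref{outward}, and let $b$ be the Busemann
function of a ray with ideal point $\nu$. Lemma \ref{outward} and
\eqref{db} give $d_zb(w)\le0$. Lemma \ref{inward} gives
$$-d_zb(w)\le\langle\nabla(-b),w\rangle\le0 .$$
So $d_zb(w)=0$, and by \eqref{db} some ray from $z$ with ideal point
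$\nu$ is perpendicular to $w$. Consequently almost all of $N$ is a short
image of a subset of $\{u\in N_z:|uw|=\pi/2\}$. This metric sphere has
$(k-1)$-dimensional measure zero, and is empty if $k=1$. Since $N$ has
positive measure, we have a contradiction. Hence $Z=Y$.

Suppose that $L$ and $L'$ are leaves through $z$, and let $c$ be a unit
speed shortest path in $T$ from $P(z)$. By \eqref{speed}, the initial
vector of $j_{L'}\circ c$ is tangent to $L$. Applying $j_L\circ P$, we
find that $|j_{L'}(c(t))\,j_L(c(t))|=o(t)$. Shortest paths do not branch,
so $j_{L'}\circ c=j_L\circ c$. Thus $L=L'$.
\end{proof}

\subsection{The complementary factor}

\begin{proof}[{\bf Proof of Theorem \ref{split}}]
By Proposition \ref{fill}, $|y\,P^{-1}(q)|=|P(y)\,q|$ for all $y\in Y$
and $q\in T$. Hence, if $b$ is a Busemann function of $T$, then
$-b\circ P$ is a limit of normalized distance functions from sets going
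to infinity. So $b\circ P$ is convex on $Y$.

Choose rays in $T$ from one point, with ideal points dense in
$T(\infty)$. Let $b_i$ be their Busemann functions, and put
$\psi=\sum2^{-i}e^{b_i}$. This convex function is unbounded on every ray,
and so is proper.

We claim that $\psi$ has a unique minimum point $t_0$. Otherwise $\psi$
is constant on a shortest path. Each $e^{b_i}$ is then affine on this
path, and since $b_i$ is convex, it is constant. By \eqref{db}, the rays
perpendicular to the path at its midpoint would have ideal points dense
in $T(\infty)$. This is impossible, since $\dim T(\infty)=s-1$.

Because $P$ is short, the lift to a leaf of a gradient curve of $-\psi$
is a gradient curve of $-\psi\circ P$. The flow of $-\psi\circ P$
therefore converges to a short retraction
$$h:Y\to F=P^{-1}(t_0),\qquad h(L)=j_L(t_0)\ \text{ for each leaf }L.$$
The map $(P,h):Y\to T\times F$ is a bijection by Proposition \ref{fill}.
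It is a homeomorphism, since limits of leaves are leaves. It follows that
the convex set $F$ has dimension $k$ and no boundary. The first identity
in this proof shows that the asymptotic cone of $F$ is the fiber over $o$
of a blow-down of $P$, which is $C(N)$. So $F$ has Euclidean growth.

We may now apply Proposition \ref{fill} to $(Y,F,h)$. Every $y\in Y$ lies
on a leaf $L$ of $P$ and on a leaf $L^*$ of $h$. As $h$ is short and is
constant on $L$, \eqref{dual} shows that $\Sigma_yL$ and $\Sigma_yL^*$
are at distance at least $\pi/2$. So $\Sigma_yL^*\subset N_y$, and
equality holds because $L^*$ has dimension $k$ and no boundary. Thus
$$T_yY=T_yL\times T_yL^* .$$
Apply \eqref{speed} to both retractions. It shows that $P$ is constant on
$L^*$, and that $(P,h)$ has speed at most one along every unit speed
shortest path. Hence $(P,h)$ is short.

Given $y$ and $y'$, let $m$ be the point on the $P$-leaf of $y$ with
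$P(m)=P(y')$. The $h$-leaf of $m$ lies in $P^{-1}(P(y'))$ and maps onto
$F$, so it contains $y'$. The two leaves are perpendicular at $m$, and
hinge comparison gives
$$|yy'|^2\le|P(y)P(y')|^2+|h(y)h(y')|^2 .$$
Therefore $(P,h)$ is an isometry.
\end{proof}

\section{The convex sets of the soul construction and the topology at
infinity}\label{infinity}

From now on, $X$ and $S$ are as in Theorem \ref{main}. We recall the
construction of $S$ from \cite{Per91}. Let $C_0$ be the minimum set of
the Cheeger--Gromoll convex exhaustion function $f$. It is nowhere dense.
If $\partial C_j\ne\varnothing$, then $\rho_j=|\partial C_j\,\cdot\,|$ is
concave on $C_j$. Put $C_j^t=\{\rho_j\ge t\}$, and let $C_{j+1}$ be the
maximum set of $\rho_j$. The last of the sets $C_j$ is $S$. Each of these
sets contains every shortest path between two of its points.

\begin{prop}\label{complement}
The inclusion $X-C_0\to X-S$ is a homotopy equivalence. If $k\ge3$, then
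for every connected open set $U\supset S$, the set $U-S$ is connected and
$\pi_1(U-S)\to\pi_1(U)$ is an isomorphism.
\end{prop}

\subsection{Pushing away from a convex set}

Let $C$ be $C_0$ or one of the sets $C_j^t$ with $t>0$, and let
$r=|C\,\cdot\,|$. We say that $z\notin C$ can {\it escape} from $C$ if
there is a direction at $z$ in which all the functions $|x\,\cdot\,|$,
$x\in C$, have derivative at least some fixed $c>0$.

Suppose that $\varphi$ is concave and that
$\min_C\varphi>\varphi(z)$. Then $d\varphi$ is uniformly positive on the
directions from $z$ to $C$, so a supporting vector at $z$ is an escape
direction. This is the argument used in \cite{CaoGe} to exclude critical
points. We apply it to $-f$ on $X$, and to $\rho_i$ at the non-boundary
points of $C_i$. It shows that every point of $X-C_0$ can escape from
$C_0$, and that every point outside
$C_j^t\cup\partial C_0\cup\dots\cup\partial C_j$ can escape from $C_j^t$.
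In particular, $r$ has no critical points near $C$.

\begin{lemma}\label{push}
Suppose that every point with $0<r\le3h$ can escape from $C$. For each
compact $K\subset X-C$ there is a homotopy $H_t:K\to X-C$, starting at
the inclusion, such that
$$r(H_1z)\ge h,\qquad r(H_tz)\le\max\{r(z),3h\},\qquad
|x\,H_tz|\ge|xz|\ \text{ for all }x\in C.$$
\end{lemma}

\begin{proof}
Choose $\eta\in(0,h]$ with $r\ge\eta$ on $K$. Define
$$\varphi_z(y)=\min_{x\in C}\,(|xy|-|xz|).$$
This function is short, is semi-concave off $C$, and depends continuously
on $z$. By the hypothesis and lower semi-continuity,
$|\nabla\varphi_z|(y)\ge c>0$ for all $y,z$ in the compact set
$\{\eta\le r\le3h\}$.

Let $\chi:\R\to[0,1]$ be continuous, with $\chi=1$ on $[0,h]$ and
$\chi=0$ on $[2h,\infty)$. Move each $z$ with $r(z)\ge\eta$ along the
gradient curve of its own function $\varphi_z$, for time $h\chi(r(z))$.
This is a continuous deformation. Since $\varphi_z\ge0$ along the curve,
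no distance to a point of $C$ falls below its initial value. A point
which moves stays in $\{r\le3h\}$. If $r(z)\le h$, then $r$ increases by
at least $c^2h$. Repeating the deformation finitely many times proves the
lemma.
\end{proof}

\begin{lemma}\label{local}
Let $C=C_j$, $y\in C$ and $\delta>0$. For all small $\delta'>0$ the
following hold.
\begin{enumerate}[{\rm (1)}]
\item If $y\in\partial C$, every compact subset of $B(y,\delta')-C$ is
contractible in $B(y,\delta)-C$.
\item If $C=S$ and $k\ge3$, every map of $S^0$ or $S^1$ into
$B(y,\delta')-C$ is null-homotopic in $B(y,\delta)-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=\Sigma_yC$ and $D=\{v\in C(A'):1\le|v|\le3\}$. Take $h$ small, and
apply Lemma \ref{push} to a compact set $K\subset B(y,h^2)-C$. Every
point $z$ on a track satisfies
$$r(z)\le3h,\qquad |xz|\ge|xy|-h^2\ \text{ for all }x\in C.$$
Taking $x$ nearest to $z$, we see that the tracks lie in $B(y,7h)$.

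Rescale by $1/h$ and let $h\to0$. By \eqref{dual}, the sets $H_1(K)$ can
accumulate only on $D$. Now use the stability embeddings of balls of
$T_yX$ into $h^{-1}X$. For small $h$, they carry any fixed compact subset
of $T_yX-C(A)$ into $B(y,\delta)-C$. Also, a neighborhood of $D$ deforms
into $D$ within $T_yX-C(A)$. So it is enough to prove the corresponding
assertions for the inclusion $D\subset T_yX-C(A)$.

In case (2), $D$ is homotopy equivalent to $S^{k-1}$ by Corollary
\ref{tangent}, or directly by niceness if $S$ is a point.

In case (1), if $C(A')$ has boundary, then $D$ is contractible.
Otherwise we apply Proposition \ref{cone} to $C(A')$, which is a short
retract because it is the minimum set of a convex function. We obtain
$T_yX=C(A')\times C(A'')$, where $C(A'')$ has no boundary. Since
$C(A)\subset C(A'')$ does have boundary, there is a point $a\in A''-A$.
Move $D\times\{o\}$ to $D\times\{a\}$, and then contract it inside
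$C(A')\times\{a\}$. This homotopy avoids $C(A)$.
\end{proof}

\subsection{Proof of Proposition \ref{complement}}

Fix $j$, and write $C=C_j$ and $C^t=C_j^t$.

First let $t$ range over a compact subinterval of $(0,\max\rho_j]$, and
take $h$ small, depending only on this interval. By Lemma \ref{push}, the
inclusion of $U_t=\{|C^t\,\cdot\,|>h/2\}$ into $X-C^t$ is a homotopy
equivalence. The sets $C^t$ vary continuously, so for nearby values
$t<t'$ we have
$$U_t\subset U_{t'}\subset X-C^t\subset X-C^{t'}.$$
Both composites of two consecutive inclusions are homotopy equivalences,
and hence all three inclusions are. So $X-C^t\to X-C^{t'}$ is a homotopy
equivalence whenever $0<t<t'$.

It remains to pass from $C$ to $C^t$. Consider a map
$$u:(D^m,\partial D^m)\to(X-C^t,\,X-C).$$
By the previous paragraph, we may assume that $u(D^m)$ meets $C$ only in
an arbitrarily thin neighborhood of $\partial C$. Triangulate $D^m$
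finely. We change $u$ only on the simplices whose images meet $C$. First
move their vertices slightly off $C$. Then fill in the skeleta one after
another by Lemma \ref{local}(1), which holds uniformly on the compact set
$\partial C$.

The new map avoids $C$ and is as close to $u$ as we wish. It is therefore
homotopic to $u$ by a small homotopy, fixed on the unchanged simplices.
This homotopy takes place near $\partial C$, and so avoids $C^t$. Thus
all relative homotopy groups vanish, and $X-C_j\to X-C_{j+1}$ is a
homotopy equivalence. This proves the first assertion.

The same procedure, with Lemma \ref{local}(2), pushes paths and $2$-disks
in $U$ off $S$. This proves the second assertion. \qed

\section{Gluing local product structures and the proof of the soul
theorem}\label{gluing}

\subsection{The model fibers}

In this subsection and the next, we assume $\dim S>0$. Let
$\lambda_i\to\infty$ and $x_i\in S$. A subsequence of
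$(\lambda_iX,\lambda_iS,P,x_i)$ converges to some $(Y,T,P,t_0)$. By
volume comparison and the compactness of $S$, both $Y$ and $T$ have
Euclidean growth, with uniform volume bounds. By stability, $Y$ and $T$
are manifolds. Theorem \ref{split} gives $Y=T\times F$.

Let $\cF$ be the set of all pointed spaces $(F,f_0)$ obtained in this
way. It is a compact family of non-collapsed $k$-dimensional spaces, and
it is invariant under scaling.

\begin{lemma}\label{manifold}
Every $F\in\cF$ is a topological manifold.
\end{lemma}

\begin{proof}
Let $\cF'$ consist of the members of $\cF$ which have a non-manifold
point within distance $1$ of $f_0$. By scaling, it suffices to show that
$\cF'$ is empty. Say that $(x,\lambda)$ is {\it $\eta$-modelled} on $F$
if the pointed pair $(\lambda X,\lambda S,x)$ is $\eta$-close to
$(\lambda S\times F,\lambda S\times\{f_0\},(x,f_0))$. For each $\eta$ and
all large $\lambda$, every $(x,\lambda)$ is $\eta$-modelled on a member
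of $\cF$.

We claim that the following holds for small $\eta$, large $\lambda$ and
$2\le\mu\le4$. If $(x,\lambda)$ is $\eta$-modelled on $F\in\cF'$, and
$(x,\lambda/\mu)$ is $\eta$-modelled on $\tilde F\in\cF$, then
$\tilde F\in\cF'$. Indeed, along a sequence of counterexamples with
$\eta\to0$, the spaces $\mu^{-1}F$ and $\tilde F$ would subconverge to
the same pointed space. It is the set of points of the limit pair whose
nearest point in $T$ is the base point. Stability then transfers the
non-manifold point to the unit ball of $\tilde F$.

Suppose that $F\in\cF'$ arises from $(x_i,\lambda_i)$, with $x_i\to x$.
For a large fixed $\lambda$ and all large $i$, the pair $(x_i,\lambda)$
is $\eta$-modelled on $C(N_x)$. Descend from $\lambda_i$ to $\lambda$ by
ratios in $[2,4]$. The claim gives $C(N_x)\in\cF'$. But $C(N_x)$ is
homeomorphic to $\R^k$, by Corollary \ref{tangent}.
\end{proof}

\subsection{Compatible charts}

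We need the deformation theorem on which Perelman's gluing argument is
based.

\begin{theorem}[Edwards--Kirby \cite{EK}, Siebenmann \cite{Si72}; see
also \cite{Kap07}]\label{deform}
Let $T$ and $F$ be manifolds, and let $K\subset W\subset T\times F$, with
$K$ compact and $W$ open. Every open embedding $W\to T\times F$
sufficiently close to the inclusion agrees on $K$ with a homeomorphism of
$T\times F$ which is as close to the identity as prescribed. If the
embedding preserves the first coordinate, the homeomorphism can be chosen
to preserve it too.
\end{theorem}

In the rest of this subsection, distances are measured in $\lambda X$.

\begin{definition}
A {\it $\delta$-chart of radius $\rho$} at $x\in S$ is an open embedding
$$g:B_S(x,\rho)\times B_F(f_0,\rho)\to X,\qquad F\in\cF,$$
which changes distances by less than $\delta$ and satisfies
$|g(x',f_0)\,x'|<\delta$ and $|P(g(x',f))\,x'|<\delta$. Two charts are
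{\it compatible} if the maps $\pr_1\circ g^{-1}$ agree on the
intersection of their images.
\end{definition}

\begin{lemma}\label{chart}
Given $m$, $\rho\in[9,10]$, $\epsilon\in(0,1]$ and $\delta>0$, there is
$\delta'>0$ such that the following holds for all large $\lambda$. Let
$g_1,\dots,g_l$, with $0\le l\le m$, be pairwise compatible
$\delta'$-charts of radius $\rho$, centered within distance $50$ of
$x\in S$. Then there is a $\delta$-chart of radius $\rho-\epsilon$ at $x$
which is compatible with the restrictions of the $g_j$ to radius
$\rho-\epsilon$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\delta'\to0$ and
$\lambda\to\infty$. Pass to a subsequence on which $l$ is constant and
all the data converge. The spaces converge to $T\times F$, and the
centers converge to points $t_j\in T$. Put
$D_j(a)=B_T(t_j,a)\times B_F(f_0,a)$.

The limit of $g_j$ preserves distances and first coordinates, and is the
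identity along $T$. It therefore has the form $\id\times\phi_j$, where
$\phi_j$ is a pointed isometric embedding of a $\rho$-ball into
$B_F(f_0,\rho)$. The map $\phi_j$ is proper, and it is open by invariance
of domain. So it is onto.

Let $H$ and $\alpha$ be stability embeddings of large balls of
$T\times F$ and $T$ into $X$ and $S$. Let $\beta_j$ be $\phi_j^{-1}$
followed by a stability embedding into the model fiber of $g_j$. The open
embeddings
$$G_j=H^{-1}\circ g_j\circ(\alpha\times\beta_j):
D_j(\rho-\epsilon/4)\to T\times F$$
converge to the inclusions. By compatibility, the maps
$\pr_1\circ G_j^{-1}$ define a single map $p$ on the union of their
images.

We combine the $G_j$ one at a time. Suppose that $G$ is an open
embedding, converging to the inclusion, with $p\circ G=\pr_1$. Then
$G_j^{-1}\circ G$ preserves first coordinates. By Theorem \ref{deform},
it agrees on a slightly shrunken overlap with a homeomorphism $\theta$
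which preserves first coordinates and converges to the identity. So $G$
and $G_j\circ\theta$ fit together on a slightly shrunken union of their
domains. The combined map is injective far along the sequence, because it
is close to the inclusion and is injective on each of the two pieces.

After $l$ steps we obtain an open embedding $G$ of
$\bigcup D_j(\rho-\epsilon/2)$, converging to the inclusion, with
$p\circ G=\pr_1$. By Theorem \ref{deform}, it agrees on
$\bigcup D_j(\rho-3\epsilon/4)$ with a homeomorphism $\Theta$ of
$T\times F$ converging to the identity. If $l=0$, take $\Theta=\id$. Put
$$g=H\circ\Theta\circ(\alpha^{-1}\times\id).$$
Far along the sequence, this is a $\delta$-chart of radius
$\rho-\epsilon$ at $x$. If $g(x',f)$ lies in the image of the restricted
chart $g_j$, then $(\alpha^{-1}(x'),f)\in D_j(\rho-3\epsilon/4)$. Hence
$\pr_1g_j^{-1}g(x',f)=x'$. So $g$ has the required properties, a
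contradiction.
\end{proof}

\begin{prop}\label{bundle}
Every neighborhood of $S$ contains an open set $E$ which is an
$\R^k$-bundle over $S$, and whose zero section $\sigma:S\to X$ is a
homotopy equivalence.
\end{prop}

\begin{proof}
Choose a maximal $1$-separated subset of $\lambda S$. By volume
comparison, it can be colored with $m$ colors, where $m$ is independent
of $\lambda$, so that points of the same color are more than $100$ apart.
Put $\epsilon=1/m$ and fix a small $\delta_m=\delta$. Choose
$\delta_0\le\delta_1\le\dots\le\delta_m$ by applying Lemma \ref{chart}
backwards, and take $\lambda$ large.

At stage $j$, we construct a $\delta_j$-chart of radius $10-j\epsilon$ at
every point of color $j$, compatible with the restrictions of all earlier
charts. At most $m$ earlier centers lie within distance $50$ of such a
point, and charts with more distant centers have disjoint images. So
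Lemma \ref{chart} applies. We end with pairwise compatible
$\delta$-charts of radius $9$. They define a map $\pi:U\to S$ on the
union $U$ of their images, and $\pi$ is locally a product projection.

Next we construct a section $\sigma$ of $\pi$. By stability and the
compactness of $\cF$, there is a function $\kappa(\eta)\to0$ such that
$B_F(f_0,\eta)$ is contractible in $B_F(f_0,\kappa(\eta))$ for all
$F\in\cF$. Suppose that $\sigma$ has been defined on the closed unit
balls about the points of the earlier colors, with $|\sigma(x)\,x|<\eta$.

Let $g$ be the chart at a point $x_0$ of the next color. Its image
contains $B_X(x_0,5)$, since $g$ is open and almost preserves distances.
On the part of $\bar B_S(x_0,1)$ where it is defined, $\sigma$ therefore
has the form $g(x,\phi(x))$, with $|\phi(x)f_0|<\eta+2\delta$. By the
homotopy extension theorem, $\phi$ extends over $\bar B_S(x_0,1)$ with
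values in $B_F(f_0,\kappa(\eta+2\delta))$. If $\delta$ is small enough,
all $m$ steps can be carried out.

By Lemma \ref{manifold}, $(U,\pi,\sigma)$ is a microbundle of rank $k$.
By the Kister--Mazur theorem \cite{Kis}, some open neighborhood
$E\subset U$ of $\sigma(S)$ is an $\R^k$-bundle with zero section
$\sigma$. As $\lambda\to\infty$, the set $U$ shrinks to $S$ and
$P\circ\sigma$ converges to the identity, in the original metric. Hence
$\sigma$ is a homotopy equivalence for large $\lambda$.
\end{proof}

\subsection{Conclusion of the proofs}

We use two theorems on topological manifolds of dimension at least five.
The first says that a closed locally flat submanifold of codimension at
least three has a mapping cylinder neighborhood, which is a compact
manifold with boundary (Edwards; Quinn \cite{Qu}). The second is the
following.

\begin{theorem}[Siebenmann's open collar theorem \cite{Si69}]\label{collar}
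Let $W$ be a connected manifold of dimension $\ge5$, with compact
boundary and one end. Suppose that $\partial W\to W$ is a homotopy
equivalence, that $\pi_1$ is stable at the end, and that the fundamental
group of the end maps isomorphically to $\pi_1(W)$. Then $W$ is
homeomorphic to $\partial W\times[0,\infty)$.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
The soul is topologically nice by Corollary \ref{tangent}. In view of the
results of \cite{SY}, \cite{Ya4} and \cite{LR} quoted in the
introduction, we may assume that $n\ge5$ and $k\ge3$.

Choose $\varepsilon$ so small that the distance from $S$ has no critical
values in $(0,2\varepsilon]$. The smaller tubes about $S$ are then
homotopy equivalent to $B(S,\varepsilon)$ by inclusion, and so is the
neighborhood retract $S$. Take $E\subset B(S,\varepsilon)$ and $\sigma$
as in Proposition \ref{bundle}. If $S$ is a point, let $E$ be a Euclidean
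neighborhood of it. Let $M\subset E$ be a mapping cylinder neighborhood
of $\sigma(S)$.

Let $X'$ be any one of $X$, $B(S,\varepsilon)$ and $E$. We check that
$X'$ has one end, at which $\pi_1$ is stable and maps isomorphically to
$\pi_1(X')$.
\begin{itemize}
\item The distance from $C_0$ has no critical points on $X-C_0$. So this
set is the product of a compact level set with $(0,\infty)$. The claim
for $X$ follows from Proposition \ref{complement}.
\item In the same way, $B(S,\varepsilon)-S$ is a product, and Proposition
\ref{complement} gives the claim for $B(S,\varepsilon)$.
\item The fiberwise one-point compactification of $E$ is a closed
manifold. The section at infinity is locally flat and has codimension
$k\ge3$. This gives the claim for $E$.
\end{itemize}

Put $W=X'-{\rm int}\,M$. The inclusion $M\to X'$ is a homotopy
equivalence. By general position with respect to $\sigma(S)$, the
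inclusions identify the fundamental groups of $\partial M$, $M$, $W$ and
$X'$. Excision in the universal cover gives
$H_*(\tilde W,\partial\tilde W)=0$. So $\partial W\to W$ is a homotopy
equivalence, and Theorem \ref{collar} shows that $X'$ is homeomorphic to
$M\cup(\partial M\times[0,\infty))$. Thus $X$ and $B(S,\varepsilon)$ are
both homeomorphic to $E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The limit $Y$ is topologically nice by \cite{Kap02}. The distance from
its base point $p$ has no critical points outside a compact set. So
$B(p,R)$ is homeomorphic to $Y$ for large $R$. By the stability and
fibration theorems, it is also homeomorphic to $B(p_i,R)$ for large $i$.
Apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The ball $B(\hat p_i,r)$ is homeomorphic to $B(\hat p_i,R\delta_i)$, to
which Corollary \ref{cor1} applies. It remains to show that $k\ge m$.

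Shortest paths from $\hat p_i$ to points at a definite distance
subconverge to rays in $Y$. By monotonicity of comparison angles, the
distances between their ideal points are at least the corresponding
comparison angles at $p$ in $Z$. Hence $\dim Y(\infty)\ge m-1$.

On the other hand, Busemann functions are constant on the soul by Lemma
\ref{const}. So all rays from a point $x$ of the soul have directions in
the $(k-1)$-dimensional space of normal directions at $x$. This gives
$\dim Y(\infty)\le k-1$, and therefore $k\ge m$. If $m=n-1$, then
$\dim Y=n$ and the soul is a point or a circle.
\end{proof}

\end{document}
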